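\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Db}{{\mathbf D}}
\newcommand{\Fb}{{\mathbf F}}
\newcommand{\Gb}{{\mathbf G}}
\newcommand{\Hb}{{\mathbf H}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Reality theorem for opers]{The reality theorem for opers of types $A$, $B$, $C$ and $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study flat bundles on a compact Riemann surface that are holomorphic and antiholomorphic opers at the same time. The analytic Langlands correspondence predicts that every such bundle is isomorphic to its complex conjugate. We prove this for $GL_n$ and for the simple groups of types $A$, $B$, $C$ and $G_2$. Fuchsian singular points are allowed, under a restriction on the exponents that is shown to be sharp, and so are irregular ones, under a growth condition. The proof applies Liouville's theorem to a subharmonic function built from two Wronski matrices.
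\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the reality problem for opers. For the general linear group, an oper is a monic holomorphic differential operator on a Riemann surface. The notion was extended to other reductive groups by A.~Beilinson and V.~Drinfeld \cite{BD}, see also the book \cite{Fr}. Opers are the spectral parameters in the analytic Langlands correspondence, which was proposed by J.~Teschner \cite{Te} and developed by P.~Etingof, E.~Frenkel and D.~Kazhdan \cite{EFK1,EFK2,EFK3}.

Let $X$ be a compact Riemann surface of genus at least two and let $G$ be a complex simple group of adjoint type, with the conjugation given by its split real form. In the space of flat $G$-bundles on $X$, the opers form a complex submanifold of half the dimension. Their complex conjugates, the antiholomorphic opers, form another one. An oper is called \emph{real} if its flat bundle is isomorphic to the conjugate bundle. Real opers clearly belong to both submanifolds.

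The reality problem asks for the converse. If a flat bundle is both a holomorphic and an antiholomorphic oper, must it be real?

A positive answer is predicted by spectral theory. In \cite{EFK1}, single-valued eigenfunctions of the quantum Hitchin system are labelled by pairs of a holomorphic and an antiholomorphic oper. The $L^2$ spectrum is conjectured to consist of real opers, and it is asked whether all single-valued eigenfunctions are square integrable. In the gauge-theoretic treatment by D.~Gaiotto and E.~Witten \cite{GW}, every intersection point of the two submanifolds gives a state, and the scalar product can be positive only if all these points are real. We call this prediction the reality conjecture. It says that a certain system of holomorphic equations has real solutions only, and in this respect it resembles the Shapiro conjecture proved in \cite{MTV}.

The abelian case is worked out explicitly in \cite{EFK1}. For $PGL_2$, real opers were studied by G.~Faltings \cite{Fa}, who proved that they are transversal intersection points, and by W.~Goldman \cite{Go}. Later S.~Baba \cite{Ba} showed that the whole intersection is discrete in this case. Pairs of Fuchsian equations with conjugate monodromies also appear in the recent finiteness theorem of S.~Tan \cite{Ta}. In higher rank, Y.~Wakabayashi \cite{Wa} obtained transversality at a special class of real opers.

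The work closest to ours is that of P.~Dimakis and R.~Wentworth \cite{DW}, who proved transversality at every real $SL_n$-oper by means of a definite Hermitian form on the tangent space. Transversality describes the intersection near a point that is already known to be real, and it does not exclude non-real points elsewhere. We have not found in the literature a proof of the reality conjecture for any simple group of rank greater than one.

Here we prove the conjecture for $GL_n$ and for all simple groups of types $A$, $B$, $C$ and $G_2$. In scalar terms, two monic differential operators on $X$ with complex conjugate monodromies must coincide. The result includes the version with marked points and unipotent monodromy considered in \cite{EFK1}. More generally, it holds for Fuchsian operators with common exponents whose real parts differ by less than $1$ at each singular point, and the constant $1$ cannot be increased. The types $D_l$ ($l\ge4$), $E_6$, $E_7$, $E_8$ and $F_4$ are not covered.

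The method comes from the finite rank theorem for Toeplitz operators due to A.~Borichev and G.~Rozenblum \cite{BR}. Given a finite sum of products of holomorphic and antiholomorphic functions, they factor the matrix of its mixed derivatives into two Wronski matrices and apply Liouville's theorem to the product of the Wronskians. A pair of opers with conjugate monodromies also produces such a sum. The argument of \cite{BR} determines its rank, but the determinant carries no further information: for $SL_n$ it is constant. We therefore take another scalar invariant of the two Wronski matrices, a trace. It is subharmonic, and its Laplacian vanishes identically only if the opers are equal.

Section 2 describes opers, their singular points, and the finite sums attached to them. The reality theorem is proved in Section 3. In Section 4 we construct non-real pairs outside the permitted range of exponents.

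\section{Opers on a Riemann surface. Densities of finite rank}

\subsection{Scalar opers}
From now on $X$ is a compact connected Riemann surface of any genus, $\Sigma\subset X$ is a finite set, possibly empty, and $X^\circ=X\setminus\Sigma$. We fix a square root of the canonical bundle $K$. A bar over a matrix means entrywise conjugation, without transposition.

An \emph{oper of order $n$} is a holomorphic differential operator $L:K^{(1-n)/2}\to K^{(1+n)/2}$ on $X^\circ$ with principal symbol $1$. In a local coordinate,
\begin{equation}\label{oper}
 L=\partial^n+a_1\partial^{n-1}+\dots+a_n .
\end{equation}
These are the $GL_n$-opers. The condition $a_1=0$ does not depend on the coordinate and singles out the $SL_n$-opers. The monic adjoint $L^*y=\sum_{k=0}^n(-1)^k\partial^{n-k}(a_ky)$, where $a_0=1$, is again an oper.

Let $f=(f_1,\dots,f_n)$ be a basis of local solutions of $Ly=0$, written as a row. Continuation along a loop $\gamma$ replaces $f$ by $f\rho(\gamma)$, and $\rho$ is the monodromy of $L$. If $a_1=0$, then $\det\rho=1$. The \emph{Wronski matrix} $\Fb$ has the rows $f,f',\dots,f^{(n-1)}$. It is invertible and satisfies
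\[
 \partial\Fb=A\Fb ,
\]
where $A$ is the companion matrix of $L$. The last row of $A$ is $-(a_n,\dots,a_1)$, and the other rows do not depend on $L$. A change of coordinate replaces $\Fb$ by $J\Fb$, where the transition matrix $J$ of the jet bundle is holomorphic, lower triangular and \emph{independent of $L$}.

We denote by $f^*$ the last column of $\Fb^{-1}$. Its entries are sections of $K^{(1-n)/2}$, and they form the classical dual basis of solutions of $L^*y=0$. To check their linear independence, let $cf^*\equiv0$ for a constant row $c$. The row $y=c\Fb^{-1}$ satisfies $y'=-yA$ and $y_n=0$. Hence $y_{k-1}=-y_k'$ for $2\le k\le n$, so $y=0$ and $c=0$. Continuation along $\gamma$ replaces $f^*$ by $\rho(\gamma)^{-1}f^*$.

\begin{definition}\label{pair}
Two opers $L_1,L_2$ of order $n$ form a \emph{conjugate pair} if they have bases of solutions $f$ and $g$, respectively, whose monodromies satisfy
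\[
 \rho_2(\gamma)=\chi(\gamma)\,\ov{\rho_1(\gamma)},\qquad \gamma\in\pi_1(X^\circ),
\]
with a scalar character $\chi$ such that $|\chi|=1$.
\end{definition}

The character is included in order to treat projective monodromy. Two $SL_n$-opers with complex conjugate monodromies in $PGL_n(\C)$ form a conjugate pair, since comparison of determinants gives $\chi^n=1$.

\subsection{Singular points}
Let $z$ be a coordinate centered at a point of $\Sigma$, and put $t=\log z$. The oper $L$ is \emph{Fuchsian} at this point if its companion matrix in the coordinate $t$ is a holomorphic function of $z$ at $z=0$. The eigenvalues $\mu_1,\dots,\mu_n$ of its value $A_0$ at $z=0$ are the \emph{exponents}. They differ from the classical Fuchs exponents by the common shift $(n-1)/2$. Since $A_0$ is a companion matrix, it is determined by the exponents.

The exponents are \emph{non-resonant} if no two of them differ by a nonzero integer. In this case every Wronski matrix in the coordinate $t$ has the form
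\begin{equation}\label{frob}
 H(z)\,e^{A_0t}\,C,
\end{equation}
where $C$ is constant, $H$ is holomorphic at $0$, and $H(0)=I$; see \cite[Ch.~4, Theorem 4.1]{CL}.

\subsection{Opers for simple groups}\label{groups}
We need the following facts from \cite{BD} and \cite[Section 4.2]{Fr}. Let $G$ be simple and of adjoint type, and let $p_{-1},h,p_1$ be a principal $\mathfrak{sl}_2$-triple in its Lie algebra. In each local coordinate, a $G$-oper has a unique canonical form
\[
 \partial+p_{-1}+v,
\]
with $v$ a holomorphic function taking values in $\ker\operatorname{ad}p_1$. The transition functions between these forms come from the principal $PGL_2$ and depend only on the coordinates. For $G=PGL_n$, the $G$-opers correspond bijectively to the operators \eqref{oper} with $a_1=0$, and their monodromy is the projectivization of $\rho$.

We call a $G$-oper on $X^\circ$ \emph{unipotent} if, at each point of $\Sigma$, the function $v$ in the coordinate $t$ is holomorphic in $z$ and vanishes at $z=0$. This is the class of opers with marked points used in \cite{EFK1}. For $PGL_n$ it consists of the Fuchsian opers with all exponents equal to zero.

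The standard representations of $\mathfrak{so}_{2l+1}$, $\mathfrak{sp}_{2l}$ and $\mathfrak g_2$ have dimensions $n=2l+1$, $2l$ and $7$. They are defined over the split real form, and they remain irreducible under the principal $\mathfrak{sl}_2$. Thus, for these groups, there is an embedding $G\subset PGL_n$ that commutes with conjugation and takes a principal triple to a principal triple. It takes canonical forms to canonical forms. Consequently it maps $G$-opers \emph{injectively} to $PGL_n$-opers, and unipotent opers to unipotent ones.

\subsection{Densities of finite rank}
By a \emph{density} we mean a smooth section $\Phi$ of $K^{(1-n)/2}\otimes\ov K{}^{(1-n)/2}$, so that $|\Phi|\,|dz|^{1-n}$ does not depend on the coordinate. Opers act on densities through the holomorphic factor.

We use repeatedly the following observation. If $\phi_j,\psi_j$ are holomorphic, the $\psi_j$ are linearly independent, and $\sum\phi_j\ov{\psi_j}\equiv0$, then all $\phi_j$ vanish. Indeed, one applies powers of $\dbar$ and recalls that the Wronskian of the $\psi_j$ is not identically zero.

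The next lemma is the argument of \cite{BR}, transferred to a compact surface.

\begin{lemma}\label{rank}
Let $X$ have genus at least two and let $\Sigma=\varnothing$. Suppose that $L,M$ are opers of order $n$ and that a density $\Phi\not\equiv0$ satisfies $L\Phi=0$ and $M\ov\Phi=0$. Then $M^*$ and $L$ form a conjugate pair.
\end{lemma}

\begin{proof}
Let $\Gb,\Hb$ be Wronski matrices of $L,M$, and let $A_L,A_M$ be their companion matrices. The matrix $\Db=(\partial^\alpha\dbar{}^\beta\Phi)_{0\le\alpha,\beta<n}$ satisfies $\partial\Db=A_L\Db$ and $\dbar\Db=\Db\ov{A_M}^{\,T}$. Hence, locally, $\Db=\Gb C\ov\Hb^{\,T}$ with a constant matrix $C$. The rank $N\ge1$ of $\Db$ is therefore the same at all points. In suitable bases $\Phi=\sum_{j=1}^Ng_j\ov{h_j}$, and the leading minor of $\Db$ of order $N$ is a product of Wronskians,
\[
 \tau=W(g_1,\dots,g_N)\,\ov{W(h_1,\dots,h_N)}\not\equiv0 .
\]
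Each Wronskian is a section of $K^{N(N-n)/2}$. So, if $\omega|dz|$ is the hyperbolic metric, $|\tau|\,\omega^{N(n-N)}$ is a continuous function on $X$. If $N<n$, its logarithm has positive Laplacian wherever $\tau\ne0$, which is impossible at a maximum point. Thus $N=n$.

Since $\Phi$ is single-valued, the monodromies of $g$ and $h$ satisfy $\rho_L\ov{\rho_M}^{\,T}=I$. It remains to note that $(\rho_M^T)^{-1}$ is the monodromy of $M^*$.
\end{proof}

Conversely, let $L_1,L_2$ be a conjugate pair on $X^\circ$. Denote by $A_1,A_2$ their companion matrices and by $\Fb,\Gb$ the Wronski matrices of the bases $f,g$ in Definition \ref{pair}. We set
\begin{equation}\label{SPhi}
 S=\Gb\,\ov\Fb^{\,-1},\qquad \Phi=S_{1n}=\sum_{j=1}^ng_j\ov{f_j^*},
\end{equation}
and call $\Phi$ the \emph{density of the pair}. Continuation along $\gamma$ multiplies $S$ and $\Phi$ by $\chi(\gamma)$, so $|\Phi|$ is single-valued. We have
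\begin{equation}\label{dS}
 \partial S=A_2S,\qquad \dbar S=-S\,\ov{A_1}.
\end{equation}
The whole matrix $S$ is controlled by the entry $\Phi$.

\begin{lemma}\label{entry}
Let $A_1,A_2$ be holomorphic companion matrices in the unit disk, with norms at most $R$. Every solution $S$ of \eqref{dS} in this disk satisfies
\[
 \|S(0)\|\le C(n,R)\sup_{|z|<1}|S_{1n}(z)| .
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such systems and solutions with $\|S(0)\|=1$ and $\sup|S_{1n}|\to0$. Each solution equals $\Gb S(0)\ov\Fb^{\,-1}$, where $\Fb,\Gb$ are the Wronski matrices equal to $I$ at the origin. Along a subsequence the coefficients, and hence the Wronski matrices, converge locally uniformly, and $S(0)\to C\ne0$. In the limit $\sum C_{jk}g_j\ov{f_k^*}\equiv0$. The $f_k^*$ are linearly independent, and so are the $g_j$. Thus $C=0$, a contradiction.
\end{proof}

\section{The reality theorem}

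The proof below rests on the identity \eqref{lap}. When $L_1$ is infinitesimally close to $L_2$, the integral of its right-hand side becomes a definite Hermitian form on the tangent space at a real oper. Positivity of this infinitesimal kind is what underlies the transversality theorems of \cite{Fa} and \cite{DW}. The identity itself holds for two opers at any distance from each other, neither of which is assumed to be real.

\begin{theorem}\label{main}
Let $L_1,L_2$ be a conjugate pair of opers of order $n$ on $X^\circ$, with density $\Phi$. Suppose that at each point of $\Sigma$, in a coordinate $z$ centered at this point, one of the following conditions holds:
\begin{itemize}
\item[(a)] both opers are Fuchsian, with the same non-resonant exponents, and $\Phi=O(|z|^{n-2})$;
\item[(b)] both opers are Fuchsian, with the same exponents, and $\Phi=O(|z|^{n-1-s})$ for some $s<1/2$;
\item[(c)] for some $r\ge1$, the coefficients of both opers satisfy $a_k=O(|z|^{-kr})$, and $\Phi=O(|z|^{(n-1)r})$.
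\end{itemize}
Then $L_1=L_2$. In particular, if $\Sigma=\varnothing$, the two opers of any conjugate pair coincide.
\end{theorem}

\begin{proof}
We keep the notation of \eqref{SPhi} and put
\[
 U=\Fb^{-1}\Gb,\qquad u=\tr(U\ov U)=\tr(S\ov S).
\]
A change of coordinate multiplies $\Fb$ and $\Gb$ on the left by the same matrix. So $U$ is a holomorphic matrix function on the universal cover of $X^\circ$. Continuation along a loop gives
\[
 U\mapsto\chi\,\rho_1^{-1}U\ov{\rho_1},\qquad
 U\ov U\mapsto\rho_1^{-1}\,U\ov U\,\rho_1 .
\]
Hence $u$ is a single-valued function on $X^\circ$. It is real, because $\ov u=\tr(\ov UU)=u$.

We now compute its Laplacian. We have $\partial U=\Fb^{-1}(A_2-A_1)\Gb$. Only the last row of $(A_2-A_1)\Gb$ can be nonzero, and this row is $(L_1-L_2)g=L_1g$. Therefore $\partial U$ is the product of a column and a row,
\begin{equation}\label{rankone}
 \partial U=f^*\,(L_1g).
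\end{equation}
Since $U$ is holomorphic,
\[
 \partial\dbar u=\tr\bigl(\partial U\,\ov{\partial U}\bigr)
 =\bigl((L_1g)\,\ov{f^*}\bigr)\bigl(\ov{(L_1g)}\,f^*\bigr).
\]
The two scalar factors on the right are complex conjugate, and the first one equals $L_1\Phi$. Thus
\begin{equation}\label{lap}
 \partial\dbar u=|L_1\Phi|^2 ,
\end{equation}
and $u$ is subharmonic.

Next we show that $u$ is bounded near each point of $\Sigma$. Suppose first that (c) holds. For small $z_0\ne0$ take the coordinate $\zeta=2(z-z_0)/|z_0|^r$. In this coordinate the coefficients of both opers and the density $\Phi$ are bounded in the disk $|\zeta|<1$, uniformly in $z_0$. By Lemma \ref{entry}, the matrix $S$, computed in the coordinate $\zeta$, is uniformly bounded at $\zeta=0$. As $u$ does not depend on the coordinate, $u(z_0)$ is bounded.

In cases (a) and (b) we use the coordinate $t=\log z$, which ranges over a left half-plane. There $A_1$ and $A_2$ are both equal to $A_0+O(|z|)$, with the same $A_0$. Passing from $z$ to $t$ multiplies $|\Phi|$ by $|z|^{1-n}$. So Lemma \ref{entry}, applied in disks of radius one, gives
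\begin{equation}\label{Sbound}
 \|S\|=O(|z|^{-s}),
\end{equation}
where we put $s=1$ in case (a).

In case (b), it follows from \eqref{dS} and \eqref{Sbound} that
\[
 \partial_tu=\tr\bigl((A_2-A_1)S\ov S\bigr)=O\bigl(e^{(1-2s)\re t}\bigr).
\]
The gradient of the real function $u$ thus decays exponentially as $\re t\to-\infty$, and $u$ is bounded.

In case (a), we write $\Fb=H_1e^{A_0t}C_1$ and $\Gb=H_2e^{A_0t}C_2$ according to \eqref{frob}. Then
\begin{equation}\label{S0}
 S=H_2S_0\ov{H_1}^{\,-1},\qquad
 S_0=e^{A_0t}\,C\,e^{-\ov{A_0}\,\ov t},\qquad C=C_2\ov{C_1}^{\,-1}.
\end{equation}
The shift $t\mapsto t+2\pi i$ multiplies $S$, and hence $S_0$, by a unimodular constant. Therefore
\[
 S_0\ov{S_0}=e^{A_0t}\,C\ov C\,e^{-A_0t}
\]
is periodic, which means that $C\ov C$ commutes with $e^{2\pi iA_0}$. By non-resonance, $A_0$ is a polynomial in $e^{2\pi iA_0}$. It follows that $S_0\ov{S_0}=C\ov C$ is constant. Writing $H_1^{-1}H_2=I+T$, where $T=O(|z|)$, we obtain
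\begin{align*}
 u&=\tr\bigl((I+T)S_0(I+\ov T)\ov{S_0}\bigr)\\
 &=\tr(C\ov C)+2\re\tr(TC\ov C)+\tr\bigl(TS_0\ov T\,\ov{S_0}\bigr).
\end{align*}
By \eqref{Sbound}, $\|S_0\|=O(|z|^{-1})$, so all three terms are bounded.

Thus $u$ is bounded and subharmonic on $X^\circ$. It extends subharmonically across the finite set $\Sigma$, and since $X$ is compact, it is constant. Now \eqref{lap} gives
\[
 \sum_{j=1}^n(L_1g_j)\,\ov{f_j^*}\equiv0 .
\]
The $f_j^*$ are linearly independent, so $L_1g_j=0$ for all $j$. The monic operators $L_1$ and $L_2$ have the same solutions, and therefore they are equal.
\end{proof}

If the exponents are close enough to each other, no assumption on $\Phi$ is needed.

\begin{corollary}\label{narrow}
Let $L_1,L_2$ be a conjugate pair of Fuchsian opers. Suppose that at each point of $\Sigma$ they have the same exponents, and that
\begin{equation}\label{strip}
 |\re(\mu_j-\mu_k)|<1\qquad\text{for all }j,k.
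\end{equation}
Then $L_1=L_2$.
\end{corollary}

\begin{proof}
The exponents are non-resonant, so \eqref{S0} applies. Let $d<1$ be the largest of the differences in \eqref{strip}. For $0\le\im t\le2\pi$ and $\re t\to-\infty$ we get $\|S\|=O(|t|^{2n}|z|^{-d})=O(|z|^{-1})$. In the coordinate $z$ this yields $\Phi=O(|z|^{n-2})$, which is condition (a).
\end{proof}

We can now answer the question as it was posed in the Introduction.

\begin{corollary}\label{conj}
Let $G$ be a simple group of adjoint type $A_l$, $B_l$, $C_l$ or $G_2$. A flat $G$-bundle on $X$ that is both a holomorphic and an antiholomorphic oper is real, and its two oper structures are complex conjugates of each other. The same is true for unipotent opers on $X\setminus\Sigma$.
\end{corollary}

\begin{proof}
Let $\rho$ be the monodromy of the bundle. By assumption, $\rho$ and $\ov\rho$ are the monodromies of two holomorphic $G$-opers. Under the embedding of Subsection \ref{groups}, these opers become a conjugate pair of scalar opers with all exponents equal to zero. The scalar opers coincide by Corollary \ref{narrow}, and by injectivity so do the $G$-opers. In particular, $\rho$ and $\ov\rho$ are equivalent in $G$.
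\end{proof}

Combining Theorem \ref{main} with Lemma \ref{rank}, we obtain a statement that does not mention monodromy.

\begin{corollary}
Let $L,M$ be opers of order $n$ on a compact Riemann surface of genus at least two. If the system $L\Phi=0$, $M\ov\Phi=0$ has a nonzero single-valued solution, then $M=L^*$.
\end{corollary}

\begin{remark}
Condition (c) admits irregular singular points, and it does not require the two opers to have the same formal type there. The Airy operator $\partial_w^2-w$ shows the size of the bound. Paired with itself, it has the density $\re\bigl(\operatorname{Ai}(w)\ov{\operatorname{Bi}(w)}\bigr)=O(|w|^{-1/2})$. In the coordinate $z=1/w$ this is condition (c) with $r=5/2$.
\end{remark}

\begin{remark}
The sign in \eqref{lap} comes from the fact that the matrix \eqref{rankone} has rank at most one. For $SO_{2l}$, the analogous matrix in the vector representation has in general rank two, and the Laplacian has no evident sign. In types $D_l$ ($l\ge4$), $E_6$, $E_7$, $E_8$ and $F_4$, no nontrivial representation remains irreducible under the principal $\mathfrak{sl}_2$. Our argument does not decide the conjecture for these groups.
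\end{remark}

\section{Sharpness of the condition on the exponents}

The following example shows that the constant $1$ in \eqref{strip} cannot be replaced by a larger one.

\begin{theorem}
Let $1<\theta<3/2$. On the sphere with four suitably chosen singular points there are two different Fuchsian $SL_2$-opers that form a conjugate pair and both have the exponents $\pm1/4$ at three of the points and $\pm\theta/2$ at the fourth. Their projective monodromies are not real.
\end{theorem}

\begin{proof}
Let $\wp$ be the Weierstrass function with periods $1$ and $i$, and let $p=(1+i)/2$. For real $s$, the function $\wp(p+s)$ is smooth, even and non-positive, and it has one double zero per period. Moreover, $\wp(p+is)=-\wp(p+s)$. Consider the Lam\'e operators
\[
 L_\lambda=\partial^2-m(m+1)\wp-\lambda,\qquad \lambda\in\mathbb R,\quad 1/2<m\le1 .
\]
Let $M_1(\lambda),M_2(\lambda)\in SL_2(\C)$ be the monodromy matrices along the segments from $p$ to $p+1$ and from $p$ to $p+i$, in the basis whose Wronski matrix at $p$ is $I$. The reflection in $p$ acts on this basis by $\sigma=\diag(1,-1)$, and $\sigma M_j\sigma=M_j^{-1}$. By these symmetries,
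\[
 M_1(\lambda)=\begin{pmatrix}x(\lambda)&b(\lambda)\\c(\lambda)&x(\lambda)\end{pmatrix},\qquad
 M_2(\lambda)=\begin{pmatrix}x(-\lambda)&ib(-\lambda)\\-ic(-\lambda)&x(-\lambda)\end{pmatrix},
\]
with real functions $x,b,c$. Hence
\[
 \tfrac12\tr\bigl(M_1(\lambda)M_2(\lambda)\bigr)=x(\lambda)x(-\lambda)+i\kappa(\lambda),
\]
where $\kappa(\lambda)=\frac12\bigl(c(\lambda)b(-\lambda)-b(\lambda)c(-\lambda)\bigr)$ is real and odd.

We use two classical facts about pairs $M_1,M_2\in SL_2(\C)$, see \cite{Go2}. Let $t_1,t_2,t_3$ be the traces of $M_1,M_2,M_1M_2$. First, the commutator has trace $t_1^2+t_2^2+t_3^2-t_1t_2t_3-2$. Second, if this trace is not $2$, the pair is irreducible and is determined by $t_1,t_2,t_3$ up to simultaneous similarity. In our case the commutator is the monodromy around the pole of $\wp$, with eigenvalues $e^{\pm2\pi im}$. The first fact gives
\begin{equation}\label{fricke}
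 \bigl(x(\lambda)^2-1\bigr)\bigl(x(-\lambda)^2-1\bigr)+\kappa(\lambda)^2=\sin^2\pi m<1 .
\end{equation}

By \eqref{fricke}, $x(0)\ne0$ for all $m\in(1/2,1]$. For $m=1$ and $\lambda=0$, the solution $\sqrt{\wp}$ changes sign along the first segment, so $x(0)=-1$. By continuity, $x(0)<0$ for all $m\in(1/2,1]$.

From now on $m=\theta-1/2$. As $\lambda\to+\infty$, we have $x(\lambda)\to+\infty$ by Sturm comparison, while $x(-\lambda)$ stays bounded by \eqref{fricke}. So there is $\lambda>0$ such that
\[
 x(\lambda)+x(-\lambda)=0 .
\]
For this $\lambda$, the pairs
\[
 \bigl(M_1(-\lambda),\,M_2(-\lambda)\bigr)\qquad\text{and}\qquad
 \bigl(-\ov{M_1(\lambda)},\,-\ov{M_2(\lambda)}\bigr)
\]
have the same three traces. They are irreducible, because $m$ is not an integer. Hence $M_j(-\lambda)=-C\ov{M_j(\lambda)}C^{-1}$, $j=1,2$, for some $C$. Conjugation by either of the involutions $\sigma$ and $C\sigma C^{-1}$ inverts both matrices $M_j(-\lambda)$. By Schur's lemma, $C\sigma C^{-1}=\pm\sigma$.

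The operators $L_{\pm\lambda}$ are even. Therefore they descend, under $w=\wp(z)$, to two different Fuchsian $SL_2$-opers on the sphere, singular at the four critical values of $\wp$. The differences of the exponents are $1/2$ at the three finite points and $m+1/2=\theta$ at infinity. The projective monodromy along any loop is a word in $M_1,M_2,\sigma$ that depends only on the loop. So the two opers have complex conjugate projective monodromies, and they form a conjugate pair.

Suppose, finally, that these projective monodromies are real. Then they are equivalent, and $L_\lambda,L_{-\lambda}$ have bases $f,g$ whose monodromies differ by a character with values $\pm1$. This character is trivial on the loop around the pole, which is a commutator. The eigenvalues $e^{\pm2\pi im}$ are distinct, so after a common change of basis we have $f_1,g_1=O(|z|^{-m})$ and $f_2,g_2=O(|z|^{m+1})$. The function $(f_1g_2-f_2g_1)^2$ is then holomorphic on the torus and vanishes at $z=0$, so it vanishes identically. Hence $f_1/f_2=g_1/g_2$. Taking Schwarzian derivatives, we get $\lambda=-\lambda$, a contradiction.
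\end{proof}

\end{document}
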